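\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\mtx}[1]{\mathbf{#1}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\title{Fully Dynamic Effective Resistances in Planar Graphs\\
in Subpolynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Schur complement of a graph Laplacian describes how an electrical network
responds at a chosen set of vertices. For two vertices it is determined by
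their effective resistance. We consider the problem of maintaining these
quantities, up to a factor $1\pm\epsilon$, in a weighted planar graph whose
edges are inserted and deleted. The best previous bound for $n$ vertices is
$\widetilde O(\sqrt n/\epsilon^2)$ operations per update and query.

We reduce this cost to $n^{o(1)}$ whenever $\epsilon\ge n^{-o(1)}$. For fixed
$\epsilon$, the expected amortized update cost and the worst-case query cost
are $\exp(O((\log n)^{2/3}(\log\log n)^{1/3}))$. Every answer is correct, the
updates may depend on earlier answers, and the operation count does not depend
on the edge weights. Given any $k$ vertices, the data structure also returns a
planar network with $kn^{o(1)}$ edges that approximates their Schur complement.

The method resembles the telescoping form of a strongly admissible
hierarchical matrix. We construct a hierarchy of local
compressions in which the output of each compression is used by only
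logarithmically many others. A change to one edge therefore invalidates only a
subpolynomial part of the hierarchy.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Weighted planar graphs model resistor networks, road networks, and discretized
diffusion in two dimensions. Many questions about such a graph concern its
response at a few vertices. This response is a Schur complement of the
Laplacian, or discrete Dirichlet-to-Neumann map. Its simplest instance is the
effective resistance between two vertices. These quantities underlie spectral
sparsification \cite{ss} and fast algorithms for planar flows \cite{dong}.

Often the graph changes over time. In the fully dynamic problem, edges are
inserted and deleted, subject only to the graph remaining planar, and any pair
of vertices may be queried at any time. Goranci, Henzinger, and Peng
\cite{ghp18} maintain $(1\pm\epsilon)$-approximate resistances with
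$\widetilde O(\sqrt n/\epsilon^2)$ operations per update and query. To our
knowledge, it has remained open since then whether any exponent below $1/2$ is
possible.

The square root comes from nested dissection \cite{lrt}. If each region is a
union of smaller regions, the largest regions of a grid have about $\sqrt n$
boundary vertices, and an update changes the Schur complement on such a
boundary. One can instead compress the small regions and partition the
compressed graph anew. All boundaries then stay short, but a compressed region
may be scattered over many regions of the next level. With the obvious bounds,
an update spreads as fast as the graph shrinks.

Our hierarchy resembles the telescoping form of an $\mathcal H^2$ matrix given by
Yesypenko \cite{yesypenko}. In that setting the same square root appears as
the rank of a weakly admissible block. The construction in \cite{yesypenko}
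sweeps from fine to coarse and solves the same one-level problem at every
scale. Each level compresses only part of its input and keeps the rest
explicitly, with each box tied to a short list of neighbors. Each level also
approximates, with fresh randomness, the problem actually handed to it, so the
errors of the levels add. We show that this organization can be achieved for
an arbitrary planar network, without any given geometry, and that it makes
updates cheap. The results are as follows.

\begin{itemize}
\item[\textbf{C1.}] \textbf{Subpolynomial updates and queries.}
We maintain $(1\pm\epsilon)$-approximate effective resistances between all
pairs of vertices at cost
\begin{equation}
\label{eq:Phi}
 \Phi=\exp\Bigl(O\bigl((\log n)^{2/3}\,
       (\log(\epsilon^{-1}\log n))^{1/3}\bigr)\Bigr)
\end{equation}
per operation (Theorem~\ref{thm:dynamic}). Randomness affects only the running
time, and updates need not respect a fixed embedding.

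\item[\textbf{C2.}] \textbf{Schur complements on demand.}
For any $k$ vertices, the same structure returns in $k\Phi$ operations a
reweighted minor of the current graph whose Schur complement is spectrally
within $1\pm\epsilon$ of the true one.

\item[\textbf{C3.}] \textbf{A one-level step with short neighbor lists.}
We shrink a planar network by an arbitrarily large factor while dividing each
box among only logarithmically many new boxes
(Proposition~\ref{prop:one-level}). Box sizes grow by a factor that does not
depend on the shrinkage. This is the main technical step.

\item[\textbf{C4.}] \textbf{A hierarchy that can be opened locally.}
Repeating the step gives a static representation in which any edge can be
restored by undoing few compressions (Theorem~\ref{thm:exposure}). It yields
labels of subpolynomial size for effective resistances under any number of
edge failures.
\end{itemize}

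\subsection{Related work}

Dynamic effective resistances in planar graphs were studied in \cite{ghp17},
and the bound $\widetilde O(\sqrt n/\epsilon^2)$ was obtained in \cite{ghp18}.
That bound holds more generally for graphs with $O(\sqrt n)$ separators. For
this larger class, \cite{ghp18} also gives a conditional lower bound of
$n^{1/2-o(1)}$ on the update time of exact algorithms with polynomially
sublinear query time. The algorithms for general graphs in \cite{dggp,cghps}
take polynomial time per update, with $n^{2/3+o(1)}\epsilon^{-O(1)}$ in
\cite{cghps}. Exact resistance labels for graphs of small treewidth appear in
\cite{liao}.

Two lines of work are closest to ours. First, Li and Schild \cite{lischild}
proved that a network with $k$ terminals is approximated by a reweighted minor
with $O(k\log k/\epsilon^2)$ edges. Chains of such minors are used in the
static distributed solver of \cite{forster}. Their theorem is our local
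compression, and we use it as a black box. Second, Filtser, Goranci, Patel,
and Probst Gutenberg \cite{fgpp} obtained subpolynomial update time for
approximate planar \emph{distances}, by making the emulators of Chang,
Krauthgamer, and Tan \cite{ckt} dynamic. The plan of recursing on planar
sparsifiers is common to their work and ours. Distance emulators do not
preserve resistances, which depend on many paths at once.

With \cite{yesypenko} we share the multilevel organization described above. We
do not need its Gaussian sampling step, since the edges are known to us.
For integral operators on a geometric tree, Minden, Damle, Ho, and Ying
\cite{minden} observed that bounded neighbor lists allow a hierarchical
factorization to be updated locally. Here the boxes must be found from the
graph, and each compressed problem must again be a planar network.

Our partition uses the random shifts of Miller, Peng, and Xu \cite{mpx}, with
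the overlap bound of \cite{mpvx}. Cutting along a shallow spanning tree goes
back to Lipton and Tarjan \cite{lt}, and setting aside the branch points of a
subtree appears in \cite{madry}. Periodically rebuilding a chain of
sparsifiers is standard; see, for example, \cite{cghps}.

\subsection{Organization}

Section~\ref{sec:one-level} describes the one-level step.
Section~\ref{sec:multilevel} builds the static hierarchy, and
Section~\ref{sec:dynamic} gives the dynamic algorithm and its guarantee.
Appendix~\ref{app:proofs} contains the main proofs.
Appendix~\ref{app:known} proves the two known lemmas that we use, in the form
needed here.

\paragraph{Notation.}
A \emph{network} $G$ is a finite multigraph, with loops allowed, whose edges
have conductances $c_e\ge0$. We identify $G$ with its edge set. Thus $|G|$ is
the number of edges and $V(G)$ is the set of their endpoints. For any set $\T$
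of vertices and $y\in\mathbb R^{\T}$, let
\[
 \En_{G,\T}(y):=\min\Bigl\{\sum_{e=uv\in G}c_e(x_u-x_v)^2:\ x|_{\T}=y\Bigr\}.
\]
This is the quadratic form of the Schur complement of the Laplacian onto $\T$.
The effective resistance between $u\ne v$ is $1/\En_{G,\{u,v\}}(1,0)$, which
may be infinite. The volume of a vertex set is the sum of its degrees.
Distances count edges and ignore conductances. Logarithms are natural. Costs
count arithmetic operations on real numbers, comparisons, and random draws.

\section{One-Level Decomposition and Compression}
\label{sec:one-level}

We begin with a planar network whose edges are grouped into boxes. The aim is
to replace it by a much smaller network, again grouped into boxes, so that
each old box affects few new ones. We first describe the compression of a
single piece and then choose the pieces.

\subsection{Reductions}

\begin{definition}
A network $H$ is a \emph{$(\T,\eta)$-reduction} of $G$ if the following hold.
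\begin{enumerate}
\item[(i)] Apart from loops, $H$ is obtained from $G$ by deleting,
contracting, and reweighting edges. No contracted set contains two vertices of
$\T$. Each contracted set takes the name of one of its vertices, namely the
one in $\T$ if there is one.
\item[(ii)] $e^{-\eta}\En_{G,\T}(y)\le\En_{H,\T}(y)\le e^{\eta}\En_{G,\T}(y)$
for all $y$.
\end{enumerate}
The vertices of $\T$ are the \emph{terminals}.
\end{definition}

A reduction of a planar network is planar. Reductions obey three rules.
\begin{enumerate}
\item[(R1)] A reduction remains a reduction if $\T$ is replaced by a subset,
or if some terminals are identified in both networks.
\item[(R2)] A $(\T,\eta')$-reduction of a $(\T,\eta)$-reduction is a
$(\T,\eta+\eta')$-reduction.
\item[(R3)] Let $G$ be the edge-disjoint union of $K,G_1,\dots,G_j$, and let
$H_i$ be a $(\T_i,\eta)$-reduction of $G_i$. Suppose that no vertex of
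$V(G_i)\setminus\T_i$ lies in $\T$ or meets an edge outside $G_i$. Then
$K\cup H_1\cup\dots\cup H_j$ is a $(\T,\eta)$-reduction of $G$.
\end{enumerate}
The first two are immediate. For (R3), minimize first over the disjoint sets
$V(G_i)\setminus\T_i$. The energy becomes that of $K$ plus
$\sum_i\En_{G_i,\T_i}$, and each term of this sum changes by a factor within
$e^{\pm\eta}$. Contracted sets from different $G_i$ can meet only in their
single terminal, so (i) holds as well.

\begin{lemma}[Li and Schild \cite{lischild}]
\label{lem:minor}
Let $G$ be a network with $k\ge1$ terminals $\T\subseteq V(G)$, and let
$0<\eta\le1$. A $(\T,\eta)$-reduction with $O(k\log(2k)/\eta^2)$ edges can be
found in an expected number of operations polynomial in $|G|$.
\end{lemma}

A \emph{compression} with error $\eta$ in a network $G$ replaces an
\emph{input} $P\subseteq G$ by an \emph{output} $P'$ that is a
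$(\T_P,\eta)$-reduction of $P$, where $\T_P\subseteq V(P)$. The vertices of
$V(P)\setminus\T_P$ are \emph{interior}, and they must meet no edge of
$G\setminus P$. We require every terminal to meet an edge of $P'$, which a
loop of conductance zero ensures. We say that the input edges are
\emph{consumed}, and we regard the output edges as new objects.

\subsection{Boxes and Layouts}

Boxes of edges may share vertices of high degree. To keep them apart in the
plane, we carry an auxiliary drawing in which shared vertices are split.

\begin{definition}
An \emph{$(s,M)$-layout} of $G$ is a plane multigraph $X$ with a partition of
its vertices into \emph{boxes}. Each edge of $X$ is \emph{real}, a
\emph{link}, or a \emph{guide}, and the following hold.
\begin{enumerate}
\item[(i)] Deleting the guides and contracting the links gives $G$.
\item[(ii)] Every edge between different boxes is a link.
\item[(iii)] Every box has volume at most $M$ and has a designated spanning
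tree of diameter at most $s$. The tree may use edges of all three kinds.
\end{enumerate}
Isolated vertices of $X$ are discarded.
\end{definition}

Thus a vertex of $G$ is a component of links, and each edge of $G$ belongs to
exactly one box. Guides carry no current. They keep the boxes connected and of
small diameter.

We control diameters with the following partition.

\begin{lemma}[Random shifts \cite{mpx,mpvx}]
\label{lem:shifts}
Let $Y$ be a multigraph with $m$ edges and at most $\nu$ vertices, where
$\nu\ge2$. Let $D\ge1$, and let disjoint vertex sets of diameter at most $D$
be given. In expected polynomial time, one can partition the vertices into
clusters so that
\begin{enumerate}
\item[(i)] each cluster induces a connected graph of radius $O(D\log\nu)$;
\item[(ii)] at most $8m/D$ edges join different clusters;
\item[(iii)] each given set meets $O(\log\nu)$ clusters.
\end{enumerate}
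\end{lemma}

Applied to the boxes of a layout, this lemma already gives few cut edges and
short neighbor lists. It does not bound the size of a cluster, since a planar
graph of small radius can be arbitrarily large. We therefore first cut the
layout into pieces of bounded size. These cuts pass through most boxes at most
once. The few boxes in which they end or branch are retained without
compression.

\subsection{The One-Level Procedure}
\label{sec:procedure}

The input is an $(s,M)$-layout $X$ of $G$, an error $\eta$, and a parameter
$t$ with $1\le t\le s$.

\subsubsection{Parts}
Contract each box to a point and apply Lemma~\ref{lem:shifts} with $D=t$. This
groups the boxes into \emph{parts}. A link between different parts is an
\emph{outer link}. Within a part $Y$, join the trees of its boxes by links
that form a breadth-first tree of the contracted part, rooted at its center.
The result is a spanning tree $\mathcal T$ of $Y$ that contains every box
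tree. We treat each part separately from here on.

\subsubsection{Colors and Retained Boxes}
Walk once around $\mathcal T$ in the plane. The walk passes both sides of each
tree edge. It also crosses each end in $Y$ of every other edge, outer links
included. We call these sides and ends \emph{positions}. There are $\vol(Y)$
of them, and the walk goes from one to the next through a corner at a vertex
of $Y$.

Let $Q$ be the cycle through the positions in this order, together with a
chord between the two ends of each nontree edge inside $Y$. After contracting
$\mathcal T$, these edges are noncrossing loops at one vertex. Hence the
chords do not cross, and $Q$ is outerplanar with maximum degree three.

We color the positions, starting with one color for the whole part. The
current coloring determines the following objects.
\begin{itemize}
\item A \emph{break} is a vertex of $Y$ with a corner at which the color
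changes. Let $\mathcal S$ be the smallest subtree of $\mathcal T$ containing
all breaks. It is empty if there are none.
\item A box is \emph{retained} if it contains a break or a vertex of degree at
least three in $\mathcal S$.
\item A position is \emph{heavy} if its edge is an outer link, lies in
$\mathcal S$, meets a retained box, or is a nontree edge whose ends have
different colors.
\end{itemize}
Heavy positions have weight $1$ and all others have weight $1/t$.

Let $C_0$ be a sufficiently large absolute constant. While some color class
has weight greater than $C_0M$, split it into two classes that each have at
least a quarter of its weight and are joined by at most nine edges of $Q$.
Recompute the weights after each split. The proof shows that such a split
always exists.

\subsubsection{Cutting Through Boxes}
Consider a box that meets $\mathcal S$ and is not retained. Its tree meets
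$\mathcal S$ in a path, possibly a single vertex, and every vertex of this
path has degree two in $\mathcal S$. Orient the path. At each of its vertices,
the two edges of $\mathcal S$ divide the other edge ends into those on the
left and those on the right.

Add a guide parallel to each edge of the path, on its right. Split every
vertex of the path into a left and a right copy, joined by a new link. The
right copy takes the new guides and the edge ends on the right. The left copy
takes all other ends. Doubling an edge and splitting a vertex along intervals
of its rotation preserve planarity, and the represented network is unchanged.

The box now has two halves, which we call \emph{cells}. Each is spanned by a
copy of a subtree of the box tree, so it has diameter at most $s$. A box
disjoint from $\mathcal S$ is a single cell. The proof shows that all
positions along a cell have the same color.

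\subsubsection{Clusters and Their Compression}
For each color $j$, let $X_j$ be the subgraph induced by the cells of that
color. Apply Lemma~\ref{lem:shifts} to $X_j$ with $D=s$, taking the cells as
the given sets. Delete all guides between different clusters. Replace each
real edge $uv$ between different clusters by a real edge $uv'$ and a link
$v'v$, where the new vertex $v'$ joins the cluster of $u$. Now only links
leave a cluster.

A cluster with no leaving link is deleted. This is a compression with no
terminals and empty output. In every other cluster, contract the internal
links, and call a vertex a \emph{port} if it meets a leaving link. Apply
Lemma~\ref{lem:minor} to the real edges, with their endpoints that are ports
as terminals. Then update the drawing as follows.
\begin{enumerate}
\item Perform the contractions and reweightings of the reduction, and turn the
deleted edges into guides. Add a real loop of conductance zero at each
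terminal.
\item While some vertex meets only guides, contract it into a neighbor.
\item Choose a breadth-first spanning tree from the image of the cluster
center, and delete all guides outside it.
\end{enumerate}
The resulting sets and the retained boxes are the boxes of the new layout.

\subsection{The One-Level Guarantee}

\begin{proposition}[One-level estimate]
\label{prop:one-level}
There is an absolute constant $C\ge3$ with the following property. Let $G$
have an $(s,M)$-layout with $m$ edges, and suppose
\[
 \Lambda\ge1,\qquad m\le e^{\Lambda},\qquad 1\le t\le s,\qquad
 st\Lambda\le M,\qquad 0<\eta\le1.
\]
Set $p:=\Lambda/\eta^2$. In expected time polynomial in $m$, the procedure
performs compressions with error $\eta$ and disjoint inputs. It returns a
$(C\Lambda s,\,CpM)$-layout of the resulting network with at most $Cpm/t$
edges. Moreover:
\begin{enumerate}
\item[(a)] each compression has at most $CtM$ input edges, and its output lies
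in one new box;
\item[(b)] each old box is either retained unchanged, or has all its real
edges consumed by at most $C\Lambda$ compressions.
\end{enumerate}
\end{proposition}

The layout shrinks by the factor $t/(Cp)$. Neither the growth of $s$ and $M$
nor the bound in (b) depends on $t$. We may therefore take $t$ much larger
than $p$. The proof is given in Appendix~\ref{app:one-level}.

\section{Multilevel Approximation}
\label{sec:multilevel}

The output of Section~\ref{sec:one-level} has the same form as its input. We
repeat the step until no edges remain, and then show how to undo just enough
of it to restore a given edge.

\subsection{The Hierarchy}
\label{sec:hierarchy}

Let $G$ be a planar network with at most $r$ edges, where $r\ge4$, and let
$0<\eta\le1$. Set
\[
 \Lambda:=\log(4r),\qquad \mu:=\log(2\Lambda/\eta).
\]
If $\mu>\Lambda$, the hierarchy consists of one compression, with input $G$,
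no terminals, and empty output. Otherwise set
\begin{equation}
\label{eq:parameters}
\begin{gathered}
 L:=\bigl\lceil\sqrt{\Lambda/\mu}\,\bigr\rceil,\qquad
 p:=\Lambda L^2/\eta^2,\qquad t:=Cp\,e^{\Lambda/L},\\
 s_\ell:=(C\Lambda)^\ell t,\qquad M_\ell:=(Cp)^\ell t^2\Lambda.
\end{gathered}
\end{equation}

Embed $G$ in the plane \cite{ht}. Replace each vertex by a path of links with
one copy for each incident edge end, in rotation order. Let each real edge
with its two endpoints be a box. This is a $(1,6)$-layout, and hence an
$(s_0,M_0)$-layout, of $G_0:=G$ with at most $3r$ edges.

For $\ell=0,\dots,L-1$, apply Proposition~\ref{prop:one-level} with error
$\eta/L$ to the $(s_\ell,M_\ell)$-layout of $G_\ell$. Its hypotheses hold
because $p\ge\Lambda$. It gives the compressions of \emph{level} $\ell$ and an
$(s_{\ell+1},M_{\ell+1})$-layout of the next network $G_{\ell+1}$. The last
layout has at most $3re^{-\Lambda}<1$ edges. Thus every edge, original or
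produced, is consumed by exactly one compression. The layouts are no longer
needed.

\subsection{Exposing Edges}

A compression is a \emph{successor} of another if it consumes one of its
output edges. The \emph{cone} of an edge $e\in G$ consists of the compression
that consumes $e$ and all compressions reached from it through successors.

Let $F\subseteq G$ be a set of \emph{exposed} edges. We call a compression
\emph{undone} if it lies in the cone of an edge of $F$, and \emph{active}
otherwise. Define
\begin{equation}
\label{eq:HF}
 H_F:=\{\text{input edges of undone compressions}\}\setminus
      \bigl(\{\text{output edges of undone compressions}\}\cup F\bigr).
\end{equation}
Then $H_F\cup F$ is the network obtained from $G$ by applying only the active
compressions.

\begin{theorem}[Local exposure]
\label{thm:exposure}
The hierarchy can be built in expected time $r^{O(1)}$. For every
$F\subseteq G$, the network $H_F$ is a $(V(F),\eta)$-reduction of
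$G\setminus F$. The network $H_\varnothing$ is empty. Adding an edge to $F$
inserts or deletes at most $\rho$ edges of $H_F\cup F$ and takes $O(\rho)$
operations, where
\begin{equation}
\label{eq:rho}
 \rho=\exp\bigl(O(\sqrt{\Lambda\mu}\,)\bigr).
\end{equation}
\end{theorem}

The proof is in Appendix~\ref{app:exposure}. The approximation is to
$G\setminus F$, so it remains valid however the exposed edges are later
changed. In particular, they may be deleted.

\begin{corollary}[Labels under edge failures]
\label{cor:labels}
Let $G$ be a simple weighted planar graph on $n\ge4$ vertices, and let
$0<\epsilon\le1/2$. Its vertices and edges can be given labels of
\[
 \exp\Bigl(O\bigl(\sqrt{\log n\,\log(\epsilon^{-1}\log n)}\,\bigr)\Bigr)
\]
numbers each with the following property. For any vertices $u,v$ and any edge
set $F_0$, the labels of $u$, $v$, and the edges of $F_0$ determine the
effective resistance between $u$ and $v$ in $G\setminus F_0$ within a factor
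$1\pm\epsilon$.
\end{corollary}

\section{The Fully Dynamic Algorithm}
\label{sec:dynamic}

As exposures accumulate, $H_F\cup F$ becomes large. It is still a planar
network, so we can compress it again. The algorithm maintains a chain of
networks $A_0,A_1,\dots,A_J$, where $A_0$ is the input graph. \emph{Stage} $i$
receives the changes to $A_i$ and produces the changes to $A_{i+1}$.

\subsection{One Stage}

We use the $r$-division theorem of Frederickson \cite{frederickson}. The edges
of a planar graph with $m$ edges can be partitioned, in $O(m\log m)$ time,
into \emph{regions} of at most $r$ edges. A \emph{boundary vertex} is one that
lies in more than one region. There are at most $C'm/\sqrt r$ incidences
between regions and boundary vertices, for an absolute constant $C'$.

This extends to parallel edges. Subdivide every edge first, and make an edge
its own region if its halves are separated. Loops carry no energy and are not
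passed between stages.

To \emph{rebuild} stage $i$, take an $r$-division of the current $A_i$ and
build the hierarchy of Section~\ref{sec:multilevel} for each region $R$. Each
region has its own exposed set $F_R$. To \emph{expose a vertex} $v$, expose
one edge at $v$ in every region $R$ with $v\in V(R)\setminus V(F_R)$. The
rebuild ends by exposing all boundary vertices. Afterwards, exposing a vertex
affects at most one region.

The stage keeps a set $K$ of explicit edges. An edge enters $K$ when it is
exposed. To insert an edge, expose its two endpoints and add it to $K$. To
delete an edge, expose it if it is not yet in $K$, and then remove it from
$K$. The stage thus represents its input and defines its output by
\begin{equation}
\label{eq:stage}
 A_i=K\cup\bigcup_R(R\setminus F_R),\qquad
 A_{i+1}:=K\cup\bigcup_R H_{F_R}.
\end{equation}
One change to $A_i$ causes at most $\lambda:=2\rho+1$ changes to $A_{i+1}$.

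\subsection{Updates and Queries}

Let $A_0$ be a simple planar graph on $n$ vertices. For a sufficiently large
absolute constant $B$, set
\begin{equation}
\label{eq:dynamic-parameters}
\begin{gathered}
 \xi:=\log(\epsilon^{-1}\log n),\qquad
 r:=\bigl\lceil\exp\bigl(B(\log n)^{2/3}\xi^{1/3}\bigr)\bigr\rceil,\qquad
 \beta:=r^{1/4},\\
 N_i:=3n/\beta^i,\qquad J:=\min\{i:N_i<1\},\qquad \eta:=\epsilon/(2J).
\end{gathered}
\end{equation}
Initially all stages are rebuilt in order. Each stage counts the updates to
$A_0$ since its last rebuild.

An \emph{update} is first propagated through all stages. We then find the
smallest $i$, if there is one, whose count exceeds
$N_{i+1}/(2\lambda^{i+1})$. We rebuild stages $i,\dots,J-1$ in order and reset
their counts. A change of weight is a deletion followed by an insertion.

A \emph{query} specifies a vertex set $\T$. For $i=0,\dots,J-1$, stage $i$
processes the changes it has received and then exposes the vertices of $\T$.
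No stage is rebuilt. We return a copy of $A_J$ and restore the previous state
from a log of the memory writes.

\subsection{The Dynamic Guarantee}

\begin{theorem}[Fully dynamic planar Schur complements]
\label{thm:dynamic}
Let $n\ge4$ and $1/n\le\epsilon\le1/2$. Consider a simple graph on $n$
vertices with arbitrary positive conductances that remains planar under a
sequence of edge insertions and deletions. With $\Phi$ as in \eqref{eq:Phi},
the algorithm has the following properties.
\begin{enumerate}
\item[(a)] Preprocessing and $U$ updates take $(n+U)\Phi$ operations in
expectation.
\item[(b)] A query on $k$ vertices $\T$ takes at most $k\Phi$ operations. It
returns a $(\T,\epsilon/2)$-reduction of the current graph with at most
$k\Phi$ edges.
\item[(c)] The effective resistance between any two vertices is found within a
factor $1\pm\epsilon$ in at most $\Phi$ operations.
\end{enumerate}
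Statements (b) and (c) hold with certainty. All three hold when the operations
are chosen with knowledge of all earlier random choices.
\end{theorem}

The proof is in Appendix~\ref{app:dynamic}. If $\epsilon\ge n^{-o(1)}$, then
$\xi=o(\log n)$ and $\Phi=n^{o(1)}$.

\section{Conclusion}

Approximate effective resistances and Schur complements of a planar network
can be maintained in subpolynomial time per operation. The square-root cost of
nested dissection disappears when the boxes of consecutive levels are allowed
to overlap, provided that each box feeds few others and the exceptional boxes
are retained.

The result is asymptotic and is stated for exact arithmetic. We have not
implemented the algorithm. The update bound is amortized, and it is not
subpolynomial when $\epsilon$ is an inverse power of $n$. The proof uses
planarity to cut through boxes. It leaves open polylogarithmic update time, as
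well as the extension to minor-free and general graphs.

\appendix

\section{Proofs of the Main Estimates}
\label{app:proofs}

We first prove the one-level estimate. We then show that a partially undone
hierarchy is still a reduction, and finally analyze the chain of stages.

\subsection{The One-Level Estimate}
\label{app:one-level}

\begin{proof}[Proof of Proposition~\ref{prop:one-level}]
All graphs in the procedure have $O(m)$ vertices and edges, so the logarithms
in Lemmas~\ref{lem:minor} and~\ref{lem:shifts} are $O(\Lambda)$. There are at
most $8m/t$ outer links. A path in the tree $\mathcal T$ of a part visits
$O(t\Lambda)$ boxes and uses at most $s$ edges inside each. Hence
\begin{equation}
\label{eq:diameter}
 \operatorname{diam}\mathcal T=O(st\Lambda)=O(M).
\end{equation}

\emph{Existence of the splits.}
A color class induces an outerplanar subgraph of $Q$, which has treewidth at
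most two. If the class has weight $W$, it therefore has at most three
positions whose removal leaves components of weight at most $W/2$ \cite{rs}.
Cut the at most nine edges of the subgraph at these positions. For $W\ge2$,
all resulting pieces have weight at most $W/2$. Collecting pieces until their
weight first reaches $W/4$ gives a set of weight between $W/4$ and $3W/4$.
This set and its complement form the required split.

\emph{The total weight.}
Fix a part $Y$. Let $W_Y$ be $\vol(Y)/t$ plus the number of outer link ends in
$Y$. Then $\sum_YW_Y\le18m/t$.

After $c$ splits, at most $9c$ edges of $Q$ join different colors. There are
therefore at most $9c$ breaks and at most $9c$ chords with two colors. The
leaves of $\mathcal S$ are breaks, so $\mathcal S$ has at most $9c$ vertices
of degree three or more. By \eqref{eq:diameter}, it has $O(cM)$ edges. At most
$18c$ boxes are retained, and they meet at most $18cM$ edges. Each edge has at
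most two positions. The total weight in $Y$ is thus at most
\[
 W_Y+C_1cM
\]
for an absolute constant $C_1\ge1$ that does not depend on $C_0$.

Take $C_0=8C_1$. Refining the coloring can only add breaks, enlarge
$\mathcal S$, and add retained boxes, so weights never decrease. After
$c\ge1$ splits, each of the $c+1$ classes has weight at least $2C_1M$. Hence
$2C_1cM\le W_Y+C_1cM$, that is, $C_1cM\le W_Y$. The splitting therefore stops,
and the final weight in $Y$ is at most $2W_Y$. Writing $w_j$ for the final
weight of color $j$ and summing over all parts, we obtain
\begin{equation}
\label{eq:weights}
 w_j\le C_0M,\qquad \sum_jw_j\le36m/t.
\end{equation}

\emph{Each cell has one color.}
This is clear if $\mathcal S$ is empty. Otherwise each component of
$\mathcal T-V(\mathcal S)$ is attached to $\mathcal S$ by one edge. Call the
component together with that edge a \emph{branch}. The walk goes around a
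branch in one stretch, and the corners within this stretch lie outside
$\mathcal S$. All positions of a branch therefore have one color. This covers
the boxes disjoint from $\mathcal S$.

Now consider a box that is cut along a path. Extend the path by the adjacent
edge of $\mathcal S$ at each end. The walk passes the left sides of these
edges in one stretch. This stretch also includes the nontree ends and the
branches attached on the left at the vertices of the path. Its corners lie in
those branches or at vertices of the path, and none of these is a break. So
the stretch has one color, which is the color of the left cell. The same
argument applies on the right.

\emph{Volume and boundary of $X_j$.}
We charge each edge end in $X_j$ to a position of color $j$. An end of an old
nontree edge is charged to its own position. An end of a tree edge outside
$\mathcal S$ is charged to a side of that edge. The remaining ends belong to
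edges of $\mathcal S$, new guides, and new links. There are at most three of
them at each copy of a path vertex, and we charge them to the corresponding
side of an edge of $\mathcal S$ at that vertex. Each position is charged
$O(1)$ times and has weight at least $1/t$. Therefore
\begin{equation}
\label{eq:volume}
 \vol(X_j)=O(tw_j).
\end{equation}

A tree edge outside $\mathcal S$ lies in a branch. It joins cells of the same
color unless it meets a retained box. An edge leaving $X_j$ is consequently an
outer link, an edge meeting a retained box, an edge of $\mathcal S$, a new
link, or a nontree edge whose ends have different colors. In every case its
end in $X_j$ is charged to a heavy position. Thus $O(w_j)$ edges leave $X_j$.

By \eqref{eq:volume} and $s\ge t$, Lemma~\ref{lem:shifts} cuts $O(w_j)$ edges
inside $X_j$. Let $b_P$ be the number of links leaving a cluster $P$ just
before it is compressed. We conclude that
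\begin{equation}
\label{eq:boundary}
 \sum_{P\text{ in }X_j}b_P=O(w_j).
\end{equation}

\emph{The operations are compressions.}
Let $v$ be an endpoint in $G$ of a real edge of the cluster $P$. If the link
component of $v$ lies entirely in $P$, then all edges of $G$ at $v$ lie in
$P$, and we declare $v$ interior. Otherwise every connected piece of that
component inside $P$ meets a leaving link and becomes a port. We then declare
$v$ a terminal.

The input in $G$ is thus obtained from the network given to
Lemma~\ref{lem:minor} by identifying some terminals. By (R1), the operation is
a compression with error $\eta$. No two ports are merged. Contracting a vertex
that meets only guides changes neither the real edges nor the connections made
by links. The new drawing therefore represents the compressed network. It is
plane, and only links join its boxes.

\emph{The new parameters.}
Each cluster has radius $O(s\Lambda)$, and contraction does not increase
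distances. Its new tree therefore has diameter $O(s\Lambda)$. The new box has
$O(pb_P)$ real edges. Each of its vertices is a port or meets a real edge, and
its guides lie in a tree. Its volume is therefore $O(pb_P)$, which is $O(pM)$
by \eqref{eq:weights} and \eqref{eq:boundary}.

Retained boxes keep their trees and volumes. All positions of their edges are
heavy, so their total volume is at most $\sum_jw_j$. The new layout has
$O(p\sum_jw_j)=O(pm/t)$ edges.

Statement (a) follows from \eqref{eq:weights} and \eqref{eq:volume}. For (b),
a box that is not retained consists of at most two cells. Each cell meets
$O(\Lambda)$ clusters, and every real edge of the box is consumed in one of
them. Finally, there are at most $2m$ splits, and each step takes expected
polynomial time.
\end{proof}

\subsection{Partially Undone Hierarchies}
\label{app:exposure}

\begin{proof}[Proof of Theorem~\ref{thm:exposure}]
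If $\mu>\Lambda$, then $H_F=G\setminus F$ for every nonempty $F$, and we may
take $\rho=r\le e^{\sqrt{\Lambda\mu}}$. Assume from now on that
$\mu\le\Lambda$. The construction makes $L\le2\sqrt\Lambda$ calls to
Proposition~\ref{prop:one-level}, each on at most $3r$ edges. Its expected
cost is $r^{O(1)}$.

\emph{Size of a cone.}
The output of a compression lies in one box. This box may be retained for
several levels, after which it is consumed by at most $C\Lambda$ compressions.
Every compression thus has at most $C\Lambda$ successors, all on later levels.
A cone contains at most $(C\Lambda)^L$ compressions, each with at most
$2CtM_L$ input and output edges. By \eqref{eq:HF}, we may take
\[
 \rho=2CtM_L(C\Lambda)^L.
\]
The changes are found by traversing the cone. Since
$\Lambda\le p\le e^{2\mu}$ and
$\sqrt{\Lambda/\mu}\le L\le2\sqrt{\Lambda/\mu}$, the choices in
\eqref{eq:parameters} give
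\[
 \log\rho=O(L\mu+\Lambda/L)=O(\sqrt{\Lambda\mu}\,).
\]

\emph{Interior vertices.}
Say that a compression \emph{leads to} $P$ if $P$ can be reached from it
through zero or more successors. We claim the following.
\begin{quote}
Let $v$ be interior to a compression $P$ of level $\ell$. Let $f$ be an edge
at $v$ that is original or is produced on a level below $\ell$. Then the
compression that consumes $f$ leads to $P$.
\end{quote}
We use backward induction on the level at which $f$ is produced, counting
original edges as level $-1$. If $f\in G_\ell$, then $P$ consumes $f$, because
$v$ is interior to $P$.

Otherwise $f$ is consumed by a compression $P_1$ on a level below $\ell$. The
output of $P_1$ has an edge $f'$ at $v$. This holds by definition if $v$ is a
terminal of $P_1$. If $v$ is interior to $P_1$, then only the output of $P_1$
can meet $v$ in the next network. That output must meet $v$, since
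$v\in V(G_\ell)$ and compressions introduce no vertices. By induction, the
consumer of $f'$ leads to $P$. Hence $P_1$ leads to $P$, which proves the
claim.

\emph{The reduction property.}
Every compression that leads to an active one is active. We can therefore
apply the active compressions to $G\setminus F$ level by level. Each finds all
its input edges present, and the final network is $H_F$.

Let $P$ be active on level $\ell$, and let $v$ be interior to $P$. By the
claim, every earlier edge at $v$ is consumed by $P$ or by an active
compression on a lower level. So when level $\ell$ is reached, the only edges
at $v$ are input edges of $P$. Also $v\notin V(F)$, since the consumer of an
exposed edge is undone.

Rule (R3) now shows that the active compressions of each level together give a
$(V(F),\eta/L)$-reduction of the network they receive. By (R2), $H_F$ is a
$(V(F),\eta)$-reduction of $G\setminus F$.
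\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:labels}]
Build the hierarchy with $r=3n$ and $\eta=\epsilon/2$. The label of an edge
lists that edge and the input and output edges of all compressions in its
cone, with identifiers, endpoints, and conductances. The label of a vertex is
its name and the label of one incident edge, if it has any.

Let $F$ consist of $F_0$ and the edges chosen for $u$ and $v$. The labels
determine $H_F$ by \eqref{eq:HF}. By Theorem~\ref{thm:exposure} and (R3),
$H_F\cup(F\setminus F_0)$ is a $(\{u,v\},\epsilon/2)$-reduction of
$G\setminus F_0$. Finally, $e^{\pm\epsilon/2}\in[1-\epsilon,1+\epsilon]$.
\end{proof}

\subsection{The Chain of Stages}
\label{app:dynamic}

\begin{proof}[Proof of Theorem~\ref{thm:dynamic}]
\emph{Parameters.}
We have $1\le\xi\le2\log n$, so $B\xi/2\le\log r\le2B\log n$. Also
$J=O(\log n)$. The quantity $\mu$ of Section~\ref{sec:hierarchy} is therefore
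$O(\xi+\log B)$, and \eqref{eq:rho} gives
\[
 \frac{\log\rho}{\log r}=O\Bigl(\sqrt{(1+\log B)/B}\,\Bigr)
\]
with an absolute implied constant. Fix $B$ so large that
\begin{equation}
\label{eq:shrink}
 2C'\rho\le r^{1/4}.
\end{equation}
For this $B$, we have $J=O(\log n/\log r)$ and
$\log\lambda=O(\sqrt{\xi\log r}\,)$. Hence
\begin{equation}
\label{eq:balance}
 J\log\lambda=O\bigl(\log n\,\sqrt{\xi/\log r}\,\bigr)
             =O\bigl((\log n)^{2/3}\xi^{1/3}\bigr).
\end{equation}
Every fixed power of $r\lambda^J\log n$ thus has the form \eqref{eq:Phi}. This
also absorbs the logarithmic cost of storing edge sets in search trees.

\emph{Correctness.}
Consider stage $i$ and a region $R$. A vertex of $V(R)\setminus V(F_R)$ lies
in no other region, because boundary vertices are exposed. It meets no edge of
$K$, because the endpoints of inserted edges are exposed. Apply
Theorem~\ref{thm:exposure} and (R3) to \eqref{eq:stage}. Then $A_{i+1}$ is a
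$(\T,\eta)$-reduction of $A_i$ for every set $\T$ whose vertices have been
exposed at this stage.

Taking $\T=\varnothing$ shows that all $A_i$ are planar once an update has
been propagated. Planarity is used only in rebuilds, which occur at such
times. During a query, $\T$ is exposed at every stage. By (R2), $A_J$ is then
a $(\T,J\eta)$-reduction of $A_0$, and $J\eta=\epsilon/2$.

\emph{Sizes.}
We show by induction on $i$ that $|A_i|\le N_i$ between operations and
whenever stage $i$ is rebuilt. This holds for $i=0$ by Euler's formula.
Immediately after a rebuild of stage $i$, \eqref{eq:shrink} gives
\[
 |A_{i+1}|\le\rho\,C'N_i/\sqrt r\le N_{i+1}/2.
\]
No earlier stage is rebuilt unless stage $i$ is rebuilt with it. Until that
happens, each update causes at most $\lambda^{i+1}$ changes to $A_{i+1}$.
Between operations, and whenever stage $i+1$ is rebuilt, the count of stage
$i$ is at most $N_{i+1}/(2\lambda^{i+1})$. Hence $|A_{i+1}|\le N_{i+1}$ at
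those times. In particular, $A_J$ is empty between operations.

\emph{Updates.}
Propagating an update costs $O(J\lambda^J\log n)$. A rebuild that starts at
stage $i$ has expected cost $(N_i+J)\,r^{O(1)}\log n$. This includes the later
stages, since the $N_i$ decrease geometrically. Such a rebuild requires more
than $N_i/(2\beta\lambda^{i+1})$ updates, and at least one, since stage $i$
was last rebuilt. Summing over $i$ gives an amortized cost of
$\lambda^J(r\log n)^{O(1)}$. Preprocessing is one rebuild from stage $0$.
With \eqref{eq:balance}, this proves (a).

\emph{Queries.}
Let $u_i$ be the number of changes that a query makes to $A_i$. Then $u_0=0$
and $u_{i+1}\le\lambda u_i+k\rho$, so $u_J\le k\lambda^J$. Since $A_J$ was
empty, the answer has at most $k\lambda^J$ edges. The cost, including
restoration, is $O(kJ\lambda^J\log n)$. This proves (b). For (c), take $k=2$
and apply Gaussian elimination to the answer, at cost $O(\lambda^{3J})$.

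Each randomized step is checked and repeated until it succeeds, so all
structural bounds hold with certainty. Each rebuild uses fresh randomness, so
its expected cost is bounded conditionally on the entire past. The operations
may therefore depend on earlier random choices.
\end{proof}

\section{Supplementary Proofs}
\label{app:known}

The two results below are known. We include their proofs to confirm that the
outputs can be checked and that the operation counts do not depend on the
conductances.

\subsection{Reweighted Minors}

The argument is that of Li and Schild \cite{lischild}. It uses the matrix
Freedman inequality \cite{tropp}. Let $\mtx Y_i$ be a martingale of symmetric
$d\times d$ matrices with $\mtx Y_0=\mtx 0$ and increments
$\norm{\mtx\Delta_i}_2\le a$. Set
$\mtx V_i=\sum_{j\le i}\E[\mtx\Delta_j^2\mid\text{past}]$. Then
\begin{equation}
\label{eq:freedman}
 \Pr\bigl\{\exists i:\ \norm{\mtx Y_i}_2\ge x,\
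           \norm{\mtx V_i}_2\le\sigma^2\bigr\}
 \le2d\exp\Bigl(-\frac{x^2/2}{\sigma^2+ax/3}\Bigr).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:minor}]
Discard edges of conductance zero, and discard loops whenever they appear.
Treat each component separately, deleting those with at most one terminal. We
may then assume that $G$ is connected and $k\ge2$.

Ground one terminal. Let $\mtx L$ be the grounded Laplacian of the current
network, and let $\mtx W$ be the principal submatrix of $\mtx L^{-1}$ on the
other terminals. It is the inverse of the grounded Schur complement. Let
$\mtx W_0$ be its initial value and set
$\mtx M=\mtx W_0^{-1/2}\mtx W\mtx W_0^{-1/2}$. For an edge $e$ with incidence
vector $\mtx b_e$, define
\[
 \tau_e=c_e\mtx b_e^*\mtx L^{-1}\mtx b_e\in(0,1],\qquad
 \mtx g_e=\sqrt{c_e}\,\mtx W_0^{-1/2}
          (\mtx L^{-1}\mtx b_e)|_{\text{terminals}}.
\]
Then $\sum_e\mtx g_e\mtx g_e^*=\mtx M$.

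By the Sherman--Morrison formula, multiplying $c_e$ by $1+z$ changes $\mtx M$
by $-\theta\mtx g_e\mtx g_e^*$, where $\theta=z/(1+z\tau_e)$. As $z$ runs from
$-1$ to $\infty$, $\theta$ runs from $-1/(1-\tau_e)$ to $1/\tau_e$. The two
ends correspond to deletion and contraction. Set
\[
 \theta_e=\min\{1/\tau_e,\,1/(1-\tau_e)\}\le2.
\]
Both values $\theta=\pm\theta_e$ are attainable, and at least one of them
removes $e$. A deletion occurs only if $\tau_e\le1/2$, so the network stays
connected.

Let $j_0=\lceil C_2k\log(2k)/\eta^2\rceil$. Repeat the following step while
the number $j$ of edges exceeds $j_0$ and $\norm{\mtx M-\mtx I}_2<\eta/2$.
Choose $e$ uniformly among the edges with $\norm{\mtx g_e}^2\le4k/j$, and
apply $\theta=\pm\theta_e$ with a fair random sign. At least $j/2$ edges are
eligible, because $\operatorname{tr}\mtx M\le2k$.

The matrix $\mtx M-\mtx I$ is a martingale whose increments satisfy
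\[
 \norm{\mtx\Delta}_2\le\frac{8k}{j_0},\qquad
 \E[\mtx\Delta^2\mid\text{past}]
 \preceq4\cdot\frac2j\cdot\frac{4k}{j}\,\mtx M
 \preceq\frac{64k}{j^2}\,\mtx I.
\]
Each value of $j$ lasts at most two steps in expectation. The sum of the
scalars $64k/j^2$ over all steps therefore has mean at most $128k/j_0$. It is
at most $\sigma^2=512k/j_0$ with probability at least $3/4$. For a
sufficiently large $C_2$, the right side of \eqref{eq:freedman} with
$x=\eta/2$ is at most $1/4$.

With probability at least $1/2$, the process thus ends with at most $j_0$
edges and $\norm{\mtx M-\mtx I}_2<\eta/2$. Then $\mtx M$ is nonsingular, so no
two terminals have been merged. Moreover,
$e^{-\eta}\mtx W_0\preceq\mtx W\preceq e^{\eta}\mtx W_0$, which gives the
required energy bounds. If the process fails, we restart it. Each step and
each test needs only Gaussian elimination on matrices of order at most $|G|$.
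\end{proof}

\subsection{Random Shifts}

The following argument is from \cite{mpx,mpvx}.

\begin{proof}[Proof of Lemma~\ref{lem:shifts}]
Draw independent exponential variables $\delta_u$ with mean $D$. Assign $v$ to
the vertex $u$ that maximizes $Z_u(v):=\delta_u-\dist(u,v)$. Ties have
probability zero. If $v$ is assigned to $u$, so is every vertex on a shortest
path from $u$ to $v$, and $\dist(u,v)\le\delta_u$. With probability at least
$7/8$, all shifts are at most $D\log(8\nu)$. This gives (i).

Fix $v$ and $j\ge1$. Condition on which $j$ vertices have the largest values
$Z_u(v)$, and on all the other values, whose maximum we call $z$. The top $j$
values are then independent, each conditioned to exceed $z$. By
memorylessness, each is at most $z+x$ with probability at most $1-e^{-x/D}$.
Hence
\[
 \Pr\{\text{at least $j+1$ values $Z_u(v)$ lie within $x$ of the largest}\}
 \le(1-e^{-x/D})^j.
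\]

If a vertex within distance $a$ of $v$ is assigned to $u$, then $Z_u(v)$ lies
within $2a$ of the largest value. Taking $j=1$ and $x=2$ shows that each edge
is cut with probability at most $2/D$. By Markov's inequality, (ii) fails with
probability at most $1/4$. Taking $x=2D$ and $j$ a sufficiently large multiple
of $\log\nu$ shows, by a union bound over the given sets, that (iii) fails
with probability at most $1/8$.

All three properties can be checked directly. We repeat until they hold, which
takes at most two trials in expectation.
\end{proof}

\end{document}
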